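# Localization and Poisson Statistics at the Spectral Edges of the Anderson Model on Random Regular Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extreme eigenvalues and eigenvectors of the Anderson model on a random $d$-regular graph with $N$ vertices, where the degree $d\ge3$ and the strength of the bounded potential are arbitrary and fixed. The extreme eigenvalues lie at distance $\pi^2\sqrt{d-1}\,(\log_{d-1}\log N+O(1))^{-2}$ from the spectral edge of the infinite tree. After unfolding, they converge to a Poisson process. All of the first $N^{1/4-\varepsilon}$ eigenvectors, and almost all of the first $N^{1/2-\varepsilon}$, are localized on $(\log N)^{1+o(1)}$ vertices. These conclusions include weak disorder, where the tree has purely absolutely continuous spectrum at the same energies. At the edge facing the Perron eigenvalue, the ground state passes from extended to localized at a critical disorder, which is the only value we exclude. The results also hold on deterministic Ramanujan graphs with few short cycles.

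## 1. Introduction

The Anderson model [7] describes a quantum particle that hops along the edges of a graph in an independent random potential. The regular tree is one of its oldest test cases [1]. The random regular graph is the standard finite version of that tree, because it has the same local geometry and no boundary. The spectral type on the tree is generally expected to govern the finite graph. Pure point spectrum should come with localized eigenvectors and Poisson statistics, and absolutely continuous spectrum with extended eigenvectors and level repulsion [3, 17].

At the band edges the available evidence points both ways. Without a potential, the extreme nontrivial eigenvalues obey the Tracy–Widom law [21]. With a weak bounded potential, the tree has purely absolutely continuous spectrum in a neighbourhood of each edge [4]. On the other hand, the states near an edge are created by rare regions of low potential, and such states appear localized [12]. This leads to the following question.

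*Are the extreme eigenvectors of the Anderson model on a large random regular graph localized or extended, and what is the joint law of the extreme eigenvalues?*

The usual proofs of edge localization also give pure point spectrum in infinite volume, so at weak disorder they cannot apply here. Moreover, the rare regions have radius only of order $\log\log N$, and a positive fraction of their vertices lie on their boundary. Finally, the adjacency matrix has the Perron eigenvalue $d$, which lies outside the spectrum of the tree and may survive the disorder.

In this paper we answer the question for the operators
$$
H^{\pm}=\pm A+V,\qquad V=\operatorname{diag}(w\,\omega_x),\tag{1.1}
$$
where $A$ is the adjacency matrix, the $\omega_x\in[0,1]$ are i.i.d., and $w>0$ is fixed. We always consider the bottom of the spectrum. After the reflection $\omega_x\mapsto1-\omega_x$, the bottom of $H^-$ describes the top of $H^+$, so both edges are covered. Section 1.1 reviews earlier work and Section 1.2 describes our results.

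### 1.1 Summary of related results

On the tree, extended states at weak disorder were found by Klein [22]. Aizenman and Warzel [4] showed that, for uniform $\omega_x$ and $w<(\sqrt{d-1}-1)^2$, the spectrum is purely absolutely continuous near both edges. More complete phase diagrams appear in [2, 15]. The density of states vanishes doubly exponentially at the edges; see Bapst and Semerjian [10] and Hoecker-Escuti and Schumacher [20]. An and Pan [6] recently found the leading constant in the second exponent for site percolation on the tree.

On finite regular graphs, the known results concern fixed energies or macroscopic windows. Geisinger [17] derived Poisson statistics from fractional moment decay of the Green function, a hypothesis that belongs to the localized phase of the tree. Liu and Lopatto [24] established a mobility edge for Gaussian disorder and large degree. In the extended phase, quantum ergodicity is proved in [5], and GOE statistics inside the band at weak disorder are obtained in [27]. None of these works identifies the extreme eigenvalues.

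The closest work is that of Biroli, Semerjian and Tarzia [12], who studied the edges of (1.1) numerically and by the cavity method. They predicted that $H^-$ has an isolated extended ground state up to a critical disorder, about $0.36$ for $d=3$ and uniform $\omega_x$. They left open what becomes of this state at larger disorder.

Poisson statistics at a spectral edge are known in other geometries: on $\mathbb Z^d$ [13, 18], for mean-field matrices with a random diagonal [23], and for sparse Erdős–Rényi graphs, where vertices of large degree are responsible [8, 19].

### 1.2 An overview of the results

In Section 3 we treat eigenvalues. Theorem 3.1 establishes the transition predicted in [12]: there is a critical value $w_c\in(0,\infty)$ such that $H^-$ has an isolated extended ground state exactly when $w<w_c$. Theorem 3.3 locates the remaining extreme eigenvalues and proves that they have Poisson statistics. Thus any fixed amount of disorder destroys the Tracy–Widom law.

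In Section 4 we treat eigenvectors. Theorem 4.2 shows that at most $M^2N^{-1/2+\varepsilon}$ of the lowest $M$ eigenvectors fail to be localized. Together with [4], this shows that the expected correspondence between the tree and the finite graph fails at the edge. It also shows that for $w>w_c$ no extended state survives among the lowest $N^{1/4-\varepsilon}$.

The paper is organized as follows. Section 2 contains the assumptions, Sections 3 and 4 the results, and Section 5 the strategy. Complete proofs are in Appendices A–D.

**Conventions.** We put $q=d-1$. The letters $c,C$ denote positive constants independent of $N$, and "w.h.p." means with probability tending to one. All graphs have maximal degree at most $d$. A set of vertices $S$ is identified with the induced subgraph, and $B(x,r)$ is the ball of radius $r$. We write $H_S$ for the restriction of $H=H^\pm$ to $S$, $\mu_k(S)$ for its $k$-th smallest eigenvalue ($+\infty$ if there is none), and $n_S(E)$ for its number of eigenvalues at most $E$. Norms without subscript are $\ell^2$ or operator norms.

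## 2. The model and the assumptions

Let $(G_N)$ be a deterministic sequence of $d$-regular graphs, where $G_N$ has $N$ vertices and $N\to\infty$ along some set of integers.

**Assumption 2.1.**

(i) All eigenvalues of $A$ except the largest have absolute value at most $2\sqrt q+o(1)$.

(ii) For every $\beta>0$ there is $\delta>0$ such that, for large $N$, each ball of radius $\delta\log N$ contains at most one cycle, and at most $N^\beta$ of these balls contain a cycle.

**Remark 2.2.** Uniformly random $d$-regular graphs satisfy the assumption w.h.p. Part (i) is Friedman's theorem [16]. For (ii), w.h.p. all balls of radius $\frac15\log_qN$ contain at most one cycle [25, Lemma 2.1], and the expected number of balls of radius $k$ with a cycle is $O(q^{2k})$ in this range. Our theorems therefore apply to random regular graphs by conditioning on the graph. They also apply to the non-bipartite Ramanujan graphs of [26], which have logarithmic girth.

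**Assumption 2.3.** The $\omega_x\in[0,1]$ are i.i.d. with a bounded density, and $\mathbb P(\omega_x\le t)\ge ct^\alpha$ for some $c,\alpha>0$ and all $t\in(0,1]$.

Let $\mathbb T$ be the $d$-regular tree with root $o$. On any tree, $H^+$ and $H^-$ are conjugate by a change of sign on one class of the bipartition. The spectrum of $H_{\mathbb T}$ begins at $E_0:=-2\sqrt q$. The integrated density of states
$$
\mathcal N(E):=\mathbb E\big\langle\delta_o,\mathbf 1_{(-\infty,E]}(H_{\mathbb T})\,\delta_o\big\rangle
$$
is continuous, vanishes at $E_0$, and is positive for $E>E_0$ [28]. By the method of moments, it is the limiting eigenvalue distribution of $H^\pm$ on $G_N$.

## 3. The extreme eigenvalues

### 3.1 The isolated eigenvalue

We begin with the effect of the Perron eigenvalue on $H^-$.

**Theorem 3.1.** *Suppose Assumptions 2.1 and 2.3 hold. The smallest eigenvalue of $H^-$ converges in probability to a number $\lambda_*(w)$ that does not depend on the sequence $(G_N)$. There is a finite $w_c\ge(\sqrt q-1)^2/\mathbb E\omega_x$ such that*
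$$
\lambda_*(w)<E_0\quad\text{for }w<w_c,\qquad\lambda_*(w)=E_0\quad\text{for }w\ge w_c .
$$
*For $w<w_c$, the normalized ground state $\psi$ satisfies $\|\psi\|_1\ge c\sqrt N$ w.h.p.*

**Remark 3.2.** For $d=3$ and uniform $\omega_x$, the lower bound on $w_c$ is $0.343\ldots$, close to the numerical value $0.36$ in [12]. A formula for $\lambda_*$ in terms of the tree is given in (C.1).

From now on $H$ is either $H^+$ with any $w>0$, or $H^-$ with $w\ne w_c$. We set $\iota=1$ if $H=H^-$ and $w<w_c$, and $\iota=0$ otherwise. When $\iota=1$, we call the smallest eigenvalue $\lambda_0$ and set it aside. In all cases $\lambda_1\le\lambda_2\le\cdots$ are the remaining eigenvalues, with orthonormal eigenvectors $\psi_1,\psi_2,\dots$

### 3.2 The eigenvalues at the band edge

**Theorem 3.3.** *Suppose Assumptions 2.1 and 2.3 hold.*

*(1) There is a constant $C$ such that, w.h.p., for all $1\le k\le\sqrt N$,*
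$$
\lambda_k=-2\sqrt q+\frac{\pi^2\sqrt q}{R_k^2}\qquad\text{with}\qquad|R_k-\log_q\log N|\le C .
$$

*(2) The point process $\sum_{k\ge1}\delta_{N\mathcal N(\lambda_k)}$ converges in distribution to the Poisson process of unit intensity on $[0,\infty)$. In particular, $\mathbb P(N\mathcal N(\lambda_1)>t)\to e^{-t}$ for all $t\geq0$.*

**Remark 3.4.** The disorder strength and the law of the potential enter part (1) only through the constant $C$. Part (2) depends on the graph only through $d$ and $N$.

## 4. The extreme eigenvectors

On an expander, exponential decay in distance corresponds to polynomial decay in volume. We use the latter.

**Definition 4.1.** A unit vector $\psi$ on $G_N$ is *$c$-localized* if for every $T\ge1$ there is a connected set $U$ with $|U|\le T\log N$ and
$$
\|\psi\mathbf 1_{U^c}\|\le c^{-1}(\log\log N)^3\,T^{-c}+N^{-c}.
$$

Such a vector has all but $o(1)$ of its mass on one connected set of $\log N\,(\log\log N)^{O(1)}$ vertices.

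**Theorem 4.2.** *Suppose Assumptions 2.1 and 2.3 hold. For every $\varepsilon>0$ there is $c>0$ such that, for any sequence of integers $1\le M=M_N<N$, w.h.p.*
$$
\#\{1\le k\le M:\ \psi_k\text{ is not }c\text{-localized}\}\le M^2N^{-1/2+\varepsilon}.
$$
*In particular, w.h.p. all $\psi_k$ with $k\le N^{1/4-\varepsilon}$ are $c$-localized, and so are all but a fraction $N^{-\varepsilon}$ of those with $k\le N^{1/2-2\varepsilon}$.*

**Remark 4.3.** By Theorem 3.3(1), these eigenvalues tend to $E_0$. At weak disorder they therefore lie in the purely absolutely continuous interval of [4]. The exponents $1/4$ and $1/2$ come from comparing the level spacing of the lowest $M$ states with a tunnelling amplitude of order $N^{-1/2}$. We do not prove that they are optimal, and we make no claim about delocalization beyond them.

## 5. Strategy of the proofs

Call a vertex low if its potential is below a small constant. We first prove a deterministic inequality: if all connected sets of low vertices have at most $q^{R-C}$ elements, then $H\ge-2\sqrt q\cos(\pi/R)$, apart from the isolated eigenvalue. On graphs with at most one cycle this follows from an explicit supersolution. It is a counterpart, for soft potentials and with $O(1)$ precision in $R$, of the subtree estimate in [6]. The Ramanujan bound then extends it to $G_N$.

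Next we surround the low clusters of size at least $c\log N$ by islands, in the spirit of the clearings in [29]. Distance is measured only along edges with two non-low endpoints. In this metric the low eigenfunctions decay at a constant rate, although the spectral gap that confines them tends to zero. As a result, the bottom of the spectrum is that of the islands, up to an error $N^{-c}$.

Poisson statistics then require Wegner and Minami estimates that are proportional to the very small density of states, as in [18]. We obtain the first by varying the potential at one boundary vertex of a cluster. We obtain the second from nodal domains and the van den Berg–Kesten inequality.

The error $N^{-c}$ is much larger than the level spacing at rank $N^{1/2-\varepsilon}$, so Theorem 4.2 needs one more step. We separate one exceptional region from the rest of the system and treat it as a perturbation of small rank, as is done for a single extreme weight in [23, 30]. After this region is resampled, the other low eigenvectors have average amplitude $N^{-1/2+o(1)}$ on it. Spectral averaging then makes resonances unlikely. A related use of spectral averaging and resampling appears in [9].

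## Appendix A. Preliminary results

### A.1 Standard tools

**(T1)** There are at most $(ed)^m$ connected sets of size $m$ containing a given vertex.

**(T2)** *Spectral averaging* [28]. For a symmetric matrix $L$ and a Borel set $J$,
$$\int_{\mathbb R}\langle\delta_x,\mathbf 1_J(L+t\delta_x\delta_x^*)\delta_x\rangle\,dt=|J|.$$

**(T3)** *Van den Berg–Kesten inequality* [11]. Let $\mathcal D$ be a decreasing event of finitely many independent real variables. The probability that two disjoint sets of variables each force $\mathcal D$ is at most $\mathbb P(\mathcal D)^2$.

**(T4)** *Davis–Kahan theorem* [14]. Let $L,L'$ be symmetric and let $\mathcal U$ be an $L$-invariant subspace on which $L\le E$. If $\|(L'-L)|_{\mathcal U}\|\le h$, then $\|\mathbf 1_{(E+\eta,\infty)}(L')|_{\mathcal U}\|\le h/\eta$.

**(T5)** *Chen–Stein bound* [31, Theorem 2]. Let $(I_i)$ be indicators such that $I_i$ is independent of the family $(I_j)_{j\notin\Gamma_i}$, where $i\in\Gamma_i$. Then $(I_i)$ is within total variation distance $4(b_1+b_2)$ of independent Poisson variables with the same means, where
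$$b_1=\sum_i\sum_{j\in\Gamma_i}\mathbb EI_i\,\mathbb EI_j,\qquad b_2=\sum_i\sum_{j\in\Gamma_i\setminus\{i\}}\mathbb EI_iI_j .$$

**(T6)** *Mass transport.* If $f(x,y)\ge0$ is an automorphism-equivariant function of the potential on $\mathbb T$, then $\mathbb E\sum_yf(o,y)=\mathbb E\sum_yf(y,o)$. Indeed, $\mathbb Ef(x,y)$ depends only on the distance between $x$ and $y$.

### A.2 Clusters and islands

Given a threshold $v>0$, a vertex is *low* if $V_x\le v$ and *high* otherwise. We write $\mathbf 1_{\rm hi}$ for the indicator of the high vertices. A *cluster* is a connected component of the set of low vertices. An edge is *high* if both its endpoints are high. Put
$$
\mathsf e(R):=-2\sqrt q\cos(\pi/R).
$$
This function decreases to $E_0$, and $\mathsf e(R-1)-\mathsf e(R)\asymp R^{-3}$.

**Lemma A.1.** *For every $b>0$ there is $C_b=C_b(q)$ with the following property. Let $G$ be a finite graph in which every component has at most one cycle, and mark its vertices low or high in any way. If $R\ge C_b$ and every cluster has at most $q^{R-C_b}$ vertices, then $\pm A+b\mathbf 1_{\rm hi}\ge\mathsf e(R)$.*

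*Proof.* We may assume that $G$ is connected. If $G$ is a tree, orient it towards a leaf. Otherwise orient the cycle cyclically and all other edges towards the cycle. Each vertex then has at most one parent and at most $q$ children. For any positive numbers $\gamma_x$, apply $2|\phi_x\phi_z|\le\gamma_x^{-1}\phi_x^2+\gamma_x\phi_z^2$ to every vertex $x$ and its parent $z$. This gives
$$
|\langle\phi,A\phi\rangle|\le\sum_x\sigma_x\phi_x^2,\qquad\sigma_x:=\gamma_x^{-1}+\sum_{y\text{ child of }x}\gamma_y .
$$
With $\theta=\pi/R$, it suffices to arrange that $\sigma_x\le2\sqrt q\cos\theta+b\mathbf 1_{\rm hi}(x)$.

Let $t_0\ge3$ be large and $C_b=2t_0+2$. For $1\le m\le q^{R-2t_0-1}$, put $t=t_0+\log_qm$ and
$$
g(m):=\frac{\sin\theta t}{\sin\theta(t+1)}=\cos\theta-\sin\theta\cot\theta(t+1).
$$
In this range $|\cot\theta(t+1)|\le1/(\theta t_0)$. Hence $g=1+O(1/t_0)$ and $\cos\theta=1-O(t_0^{-2})$. The derivatives in $t$ satisfy $g_t>0$ and
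$$g_{tt}=-2\theta\cot(\theta(t+1))\,g_t\le(2/t_0)\,g_t\le g_t\log q .$$
Therefore $g$ is concave as a function of $m$.

If $G$ has a cycle consisting of low vertices only, set $\gamma_x=1$ on it. At every other vertex set $\gamma_x=q^{-1/2}g(m_x)$, with $m_x$ defined recursively. For high $x$, let $m_x=1$. For low $x$, let $m_x$ be the sum of $q$ numbers: the values $m_y$ of its children, and a $1$ for each missing child. By induction, $m_x=1+(q-1)k_x$, where $k_x$ counts $x$ and its descendants reached through low vertices. So $m_x$ lies in the domain of $g$.

For a low vertex not on an all-low cycle, concavity gives, with $t=t_0+\log_qm_x$,
$$
\sigma_x\le\frac{\sqrt q}{g(m_x)}+\sqrt q\,g(m_x/q)=\sqrt q\,\frac{\sin\theta(t+1)+\sin\theta(t-1)}{\sin\theta t}=2\sqrt q\cos\theta .
$$
For a high vertex, $\sigma_x\le2\sqrt q+O(1/t_0)$. On an all-low cycle, $\sigma_x\le2+(q-1)/\sqrt q+O(1/t_0)$, and $2+(q-1)/\sqrt q<2\sqrt q$. Both bounds suffice when $t_0$ is large. $\square$

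Marking all vertices low and letting $R\to\infty$ shows that such graphs have $\|A\|\le2\sqrt q$.

Fix an integer $\ell$. A vertex is *exceptional* if it belongs to a connected set $W$ with $\ell\le|W|\le d\ell$ that has at least $|W|/(d+2)$ low vertices. With $p=\mathbb P(V_x\le v)$ and $p$ small, (T1) gives, in any graph,
$$
\mathbb P(x\text{ is exceptional})\le\sum_{m\ge\ell}\big(2ed\,p^{1/(d+2)}\big)^m.\tag{A.1}
$$
A graph is *tame* if it has no exceptional vertex and each ball of radius $\ell$ contains at most one cycle. Induced subgraphs of tame graphs are tame. In a tame graph,
$$
\text{every connected set }W\text{ with at least }|W|/(d+2)\text{ low vertices has }|W|<\ell.\tag{A.2}
$$
Indeed, a connected set of size at least $\ell$ can be partitioned into connected pieces with sizes in $[\ell,d\ell]$. To do so, root a spanning tree at a leaf, repeatedly remove a minimal subtree of size at least $\ell$, and merge the remainder with the last piece.

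**Definition A.2.** Let $r\geq1$ be an integer and $s\ge8r+4$. The *core* $K$ is the union of the clusters with more than $s$ vertices. Let $D(x)$ be the least number of high edges on a path from $x$ to $K$, and let $\Omega=\{D\le r\}$. The components of $\Omega$ are the *$(s,r)$-islands*.

Distinct islands are not adjacent, and an island contains all neighbours of its core vertices. The following two facts are immediate for an induced subgraph $G'\subset G$. Every island of $G'$ is contained in an island of $G$. Every island of $G$ that is contained in $G'$ is an island of $G'$, with the same core and the same $D$.

**Lemma A.3.** *In a tame graph, each island $\Lambda$ has fewer than $\ell$ core vertices and diameter less than $\ell$. In particular it has at most one cycle. For each integer $t\ge0$, the set $\{x\in\Lambda:D(x)\le t\}$ lies in a connected set of size at most $(d+2)^{2t+2}\ell$.*

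*Proof.* Suppose $\Lambda$ contains $k$ core clusters. Each vertex of $\Lambda$ is joined within $\Lambda$ to one of them by a path with at most $r$ high edges. As $\Lambda$ is connected, the clusters can be linked by $k-1$ paths in $\Lambda$, each with at most $2r+1$ high edges. Given $x,y\in\Lambda$, add two paths joining them to the core. Let $W$ be the union of the clusters and these $k+1$ paths, and let $m\ge ks$ be its number of low vertices.

A high vertex of $W$ is adjacent to a low vertex of $W$, or is an endpoint of a high edge on one of the paths. Hence
$$|W|\le m+dm+2(k+1)(2r+1)\le(d+2)m.$$
By (A.2), $|W|<\ell$. This proves the first claims.

Put $U_{-1}=W$ and $U_t=W\cup\{x\in\Lambda:D(x)\le t\}$. These sets are connected. A high vertex of $U_t\setminus U_{t-1}$ is adjacent to $U_{t-1}$ or to a low vertex of $U_t$. If $|U_t|\ge\ell$, then (A.2) gives $|U_t|\le(d+1)|U_{t-1}|+\frac{d+1}{d+2}|U_t|$. Thus $|U_t|\le\max\{\ell,(d+2)^2|U_{t-1}|\}$, and the last claim follows. $\square$

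We shall use the discrete IMS formula. Let $\vartheta$ be a function that is constant across non-high edges and changes by at most $\tau$ across high edges. Put $\chi_1=\cos\vartheta$ and $\chi_2=\sin\vartheta$. For $L=\pm A+\text{diagonal}$, the matrix $L-\sum_i\chi_iL\chi_i$ has entries $\pm A_{xy}(1-\cos(\vartheta_x-\vartheta_y))$. Therefore
$$
L\ge\chi_1L\chi_1+\chi_2L\chi_2-\tfrac12d\tau^2\,\mathbf 1_{\rm hi}.\tag{A.3}
$$

**Lemma A.4.** *Fix $v>0$ and $\zeta\in[0,1)$. There are $\varepsilon_0,C_1>0$, depending only on $d,w,v,\zeta$, with the following property. Let $G$ be a finite tame graph such that*
$$
\pm A+\zeta V+Z\ge E_0-\varepsilon_0\quad\text{for some }Z\ge0\text{ with }\operatorname{rank}Z\le j,\ \|Z\|\le d.\tag{A.4}
$$
*If $R\ge C_1$ and every cluster has at most $q^{R-C_1}$ vertices, then $H+Z'\ge\mathsf e(R)$ for some $Z'\ge0$ of rank at most $j$.*

*Proof.* Let $b=(1-\zeta)v/2$. Choose $r_0$ with $d\pi^2/(8r_0^2)\le b$, let $s_0=8r_0+4$, and consider the $(s_0,r_0)$-islands. Apply (A.3) with $\vartheta=\frac\pi2\min\{D/r_0,1\}$. Since $(1-\zeta)V\ge2b\mathbf 1_{\rm hi}$,
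$$
H\ge\chi_1L\chi_1+\chi_2L\chi_2,\qquad L:=\pm A+\zeta V+b\mathbf 1_{\rm hi}.
$$
The function $\chi_1$ is supported on the islands. By Lemmas A.1 and A.3, $\chi_1L\chi_1\ge\mathsf e(R)\chi_1^2$ if $C_1\ge C_b$.

The function $\chi_2$ vanishes on the core. Let $\phi$ vanish on the core, and split it as $\phi_{\rm lo}+\phi_{\rm hi}$ according to the type of the vertex. Let $Q$ be the nonnegative quadratic form of $\pm A+\zeta V+Z-E_0+\varepsilon_0$, where $\varepsilon_0\le1$. The vector $\phi_{\rm lo}$ lives on clusters of size at most $s_0$, and each has at most one cycle by tameness. So Lemma A.1 gives
$$
c\|\phi_{\rm lo}\|^2\le Q(\phi_{\rm lo})\le2Q(\phi)+2Q(\phi_{\rm hi})\le2Q(\phi)+C\|\phi_{\rm hi}\|^2 .
$$
Hence $Q(\phi)+b\|\phi_{\rm hi}\|^2\ge c'\|\phi\|^2$, with $c'\in(0,1]$ independent of $\varepsilon_0$. Take $\varepsilon_0=c'/2$. Then $\chi_2(L+Z)\chi_2\ge(E_0+c'/2)\chi_2^2$, and this is at least $\mathsf e(R)\chi_2^2$ when $C_1$ is large. The lemma follows with $Z'=\chi_2Z\chi_2$. $\square$

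When (A.4) holds, we say that $G$ has *defect at most $j$*. This property passes to induced subgraphs, and trees have defect $0$. We enlarge $C_1$ so that $C_1\ge C_{v/2}$.

### A.3 Choice of parameters

**Lemma A.5.** *There are an integer $C_0$ and $c_1\in(0,1)$, depending only on $d$ and the law of $V_x$, such that the following holds for large $N$ with*
$$
R:=\lfloor\log_q\log N\rfloor-C_0,\qquad E_*:=\mathsf e(R).
$$

*(a) On $\mathbb T$, $\ \mathbb P\big(\mu_1(B(o,R))\le\mathsf e(R+1)\big)\ge N^{-1/8}$.*

*(b) For every finite graph $B$ with at most one cycle, $\ \mathbb P(\mu_1(B)\le E_*)\le|B|\,N^{-c_1}$.*

*Proof.* (a) We use the radial test function of [10, 12]. Take a $q$-ary subtree rooted at $o$, with levels $j=1,\dots,R+1$, where level $j$ has $q^{j-1}$ vertices. The function $q^{-j/2}\sin(\pi j/(R+2))$ is an eigenfunction of $-A$ on this subtree, with eigenvalue $\mathsf e(R+2)$. After normalization, its mass on level $R+2-k$ is at most $Ck^2R^{-3}$.

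Suppose $V\le tk^{-4}$ on level $R+2-k$ for every $k$, where $t$ is a small constant. Then the energy of this function is at most $\mathsf e(R+2)+CtR^{-3}\le\mathsf e(R+1)$. By Assumption 2.3, this event has probability at least
$$\exp\Big(-C\sum_{k\ge1}q^{R-k}\log(k+1)\Big)\ge\exp(-C'q^R).$$
The right side is at least $N^{-1/8}$ when $C_0$ is large.

(b) Choose a threshold $v_*$ with $\mathbb P(V_x\le v_*)\le1/(e^2d)$. If $\mu_1(B)\le E_*<\mathsf e(R-1)$, then Lemma A.1 with $b=v_*$ produces a $v_*$-cluster with more than $q^{R-1-C_b}\ge c_1\log N$ vertices. By (T1), this has probability at most $|B|e^{-c_1\log N}$. $\square$

The remaining parameters are fixed in the following order.

1. Let $\beta\in(0,c_1/100)$ be arbitrary.
2. Let $\ell=\lceil\delta\log N\rceil$. Here $\delta$ is so small that balls of radius $10\ell$ have at most $N^\beta$ vertices and Assumption 2.1(ii) holds for this radius.
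3. Let $v\in(0,w)$ be so small that (A.1) is at most $N^{-10}$.
4. Let $\zeta\in(w_c/w,1)$ if $H=H^-$ and $w>w_c$, and $\zeta=0$ otherwise.
5. Let $s=q^{R-2-C_1}$ and $r=\lfloor(s-4)/8\rfloor$, so that $s\asymp r\asymp\log N$. From now on, islands are $(s,r)$-islands.
6. Let $\kappa>0$ satisfy $d(\cosh\kappa-1)\le v/2$. Choose $\sigma\in(0,\beta]$ so that $e^{-\kappa r/2}\le N^{-3\sigma}$ for large $N$, and put
$$\eta=N^{-\sigma},\qquad h=\eta^2.$$

### A.4 Reduction to the islands

**Proposition A.6.** *Let $G$ be a finite tame graph with defect at most $j$, and let $N$ be large. Let $P$ be the spectral projection of $H_\Omega$ onto $(-\infty,\mathsf e(R-1)]$. We regard $P$ and $H_\Omega$ as operators on $\ell^2(G)$ that vanish outside $\Omega$.*

*(a) If $\Lambda$ is an island and $u$ is an eigenvector of $H_\Lambda$ with eigenvalue $\mu\le\mathsf e(R-1)$, then $\|e^{\kappa D}u\|\le CR^3\|u\mathbf 1_K\|$.*

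*(b) $\|(H-H_\Omega)P\|\le h$.*

*(c) The compression $H'$ of $H$ to the range of $1-P$ has at most $j$ eigenvalues in $(-\infty,E_*+R^{-4}]$.*

*Consequently $\|H-(H_\Omega P\oplus H')\|\le h$, and*
$$
n_\Omega(E)\le n_G(E)\le n_\Omega(E+h)+j\qquad(E\le E_*).\tag{A.5}
$$

*Proof.* (a) This is an Agmon estimate. By Lemma A.1 with $b=v/2$,
$$
H_{\Lambda\setminus K}-\mu\ge cR^{-3}+\tfrac v2\mathbf 1_{\rm hi}.\tag{A.6}
$$
Let $f=u\mathbf 1_{K^c}$ and $g=e^{\kappa D}f$. Then
$$
\langle e^{2\kappa D}f,(H_\Lambda-\mu)f\rangle=\langle g,(H_\Lambda-\mu)g\rangle\pm\sum_{x,y}A_{xy}\big(\cosh\kappa(D(x)-D(y))-1\big)g_xg_y .
$$
Only high edges contribute to the sum, so it is at most $\frac v2\|g\mathbf 1_{\rm hi}\|^2$ in absolute value. The right side is therefore at least $cR^{-3}\|g\|^2$. On $\Lambda\setminus K$ we have $(H_\Lambda-\mu)f=\mp A(u\mathbf 1_K)$, and this function is supported where $D=0$. So the left side is at most $d\|g\|\|u\mathbf 1_K\|$, which proves (a).

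(b) By (A.6) and interlacing, each island has fewer than $\ell$ eigenvalues at most $\mathsf e(R-1)$. Since $P$ is block diagonal over the islands, (a) gives
$$
\|\mathbf 1_{\{D\ge r/2\}}P\|\le C\sqrt\ell\,R^3e^{-\kappa r/2}\le h/d.\tag{A.7}
$$
Now $(H-H_\Omega)P=\pm\mathbf 1_{\Omega^c}AP$, and edges leave $\Omega$ only from $\{D=r\}$. This proves (b).

(c) Apply (A.3) with $\vartheta=\frac\pi2\min\{1,(2D/r-1)_+\}$. Let $\phi$ be a unit vector with $P\phi=0$. By (A.7), $\|P\chi_1\phi\|=\|P(\chi_1-1)\phi\|\le h$. As $\chi_1$ is supported in $\Omega$,
$$
\langle\chi_1\phi,H\chi_1\phi\rangle\ge\mathsf e(R-1)\|\chi_1\phi\|^2-Ch^2 .
$$
The function $\chi_2$ vanishes on $K$, and Lemma A.4 gives $H_{G\setminus K}+Z'\ge\mathsf e(R-2)$. Hence
$$
\langle\phi,(H+\chi_2Z'\chi_2)\phi\rangle\ge\mathsf e(R-1)-Ch^2-Cr^{-2}>E_*+R^{-4}.
$$
This proves (c).

Finally, $(H-H_\Omega)P$ has range in $\ell^2(\Omega^c)$, so it is the off-diagonal block of $H$ with respect to $P$. This gives the norm bound. The inequalities (A.5) follow from interlacing and Weyl's inequality. $\square$

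**Lemma A.7.** *There is a number $a=(\log N)^{-C}$ with the following property. Let $\Lambda$ be an island of a finite tame graph. Suppose $\Lambda$ is a tree, its vertices have degree $d$ in the graph, and $\mu_1(\Lambda)\le E_*$. Let $u$ be its normalized ground state. Then $u(y)^2\ge a$ at some high vertex $y\in\Lambda$ adjacent to the core.*

*Proof.* The proof of Proposition A.6(a) uses only tameness. With Lemma A.3 it gives a core vertex $x$ with $u(x)^2\ge cR^{-6}/\ell$. Since $\Lambda$ is a tree, $|u|$ is the ground state of $-A+V$ on $\Lambda$. Its eigenvalue equation shows that $|u(z)|\ge|u(z')|/(w+d)$ for adjacent $z,z'\in\Lambda$.

The cluster of $x$ has fewer than $\ell$ vertices, each with $d$ neighbours in the tree $\Lambda$. It therefore has a high neighbour $y$ within distance $\log_q\ell+1$ of $x$. As $\ell\asymp\log N$, the claim follows. $\square$

## Appendix B. Local estimates and good configurations

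### B.1 Wegner and Minami estimates in the tail

Write $B_x=B(x,\ell)$ and $B_x^+=B(x,5\ell)$. Let $\Lambda_x$ be the island of the graph $B_x$ that contains $x$, taken to be empty if there is none. The *leader* of an island is its core vertex of smallest potential. Set
$$
I_x(E):=\mathbf 1\{x\text{ is the leader of }\Lambda_x,\ \mu_1(\Lambda_x)\le E\}.
$$
This variable depends only on the potential in $B_x$. Lemma A.3 and the facts after Definition A.2 give:
$$
\text{if }G'\supset B_x\text{ is a tame induced subgraph, then }\Lambda_x\text{ is the island of }G'\text{ containing }x.\tag{B.1}
$$
On $\mathbb T$, define
$$
\nu(E):=\mathbb E\,I_o(E),\qquad F(E):=\mathbb P(\mu_1(B_o^+)\le E).
$$
Let $\mathcal E$ be the event that $B(o,7\ell)$ is tame. Then $\mathbb P(\mathcal E^c)\le N^{-9}$.

**Lemma B.1.** *For $E\le E_*$ and $0<t\le1$:*

*(a) $\mathbb P(\mu_2(B_o^+)\le E)\le F(E)^2$;*

*(b) $F(E)\le N^\beta\nu(E+h)+N^{-9}$;*

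*(c) $\nu(E)-\nu(E-t)\le t(\log N)^C\,\nu(E)+N^{-8}$.*

*Proof.* (a) Work with $H^-$ on $B_o^+$. A second eigenvector changes sign, so it can be written $\phi_+-\phi_-$ with nonzero nonnegative parts of disjoint supports $S_\pm$. The off-diagonal entries of $H^-$ are nonpositive, and therefore
$$\langle\phi_\pm,(H^--\mu_2)\phi_\pm\rangle=\langle\phi_+,H^-\phi_-\rangle\le0.$$
So $\mu_1(S_\pm)\le\mu_2$. If $\mu_2\le E$, the potentials on $S_+$ and on $S_-$ each force the decreasing event $\{\mu_1(B_o^+)\le E\}$. Apply (T3).

(b) Suppose $\mathcal E$ holds and $\mu_1(B_o^+)\le E$. By (A.5), the tree $B_o^+$ has an island with ground energy at most $E+h$. This island is contained in an island of $B(o,7\ell)$, whose leader $y$ lies in $B(o,6\ell)$. By (B.1), $I_y(E+h)=1$. A union bound over $y$ proves (b).

(c) Let $\mathcal P_y$ be the event that all of the following hold:

- $y$ is high and adjacent to the core of $\Lambda_y$;
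- $\mu_1(\Lambda_y)\in(E-t,E]$;
- the ground state $u$ of $\Lambda_y$ satisfies $u(y)^2\ge a$.

Let the leader of $\Lambda_y$ send unit mass to $y$ whenever $\mathcal P_y$ occurs. Each vertex receives at most one unit. If $\mathcal E$ holds and $I_o(E)-I_o(E-t)=1$, then $o$ sends at least one unit, by Lemma A.7 and (B.1). Thus (T6) gives
$$
\nu(E)-\nu(E-t)\le\mathbb P(\mathcal P_o)+N^{-9}.
$$

Condition on the potential away from $o$. As $V_o$ varies over $(v,w]$, the set $\Lambda_o$ does not change, and $\mu_1(\Lambda_o)$ increases with derivative $u(o)^2$. So the values of $V_o$ for which $\mathcal P_o$ holds have Lebesgue measure at most $t/a$.

Suppose there is such a value. Replacing it by any $V_o\le v$ makes $o$ a core vertex, can only enlarge $\Lambda_o$, and can only lower $\mu_1(\Lambda_o)$. Let $\mathcal C$ be the event that $o$ is a core vertex of $\Lambda_o$ and $\mu_1(\Lambda_o)\le E$. Since $p=\mathbb P(V_o\le v)$ is a positive constant,
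$$
\mathbb P(\mathcal P_o)\le\frac{Ct}{ap}\,\mathbb P(\mathcal C).
$$

For the last step, whenever $I_y(E)=1$ and $\Lambda_y$ has fewer than $\ell$ core vertices, let each of them send unit mass to $y$. On $\mathcal C\cap\mathcal E$, the root sends at least one unit. So (T6) gives $\mathbb P(\mathcal C)\le\ell\,\nu(E)+N^{-9}$. The three bounds together prove (c). $\square$

### B.2 Comparison with the density of states

**Proposition B.2.** *Let $E^\circ=\mathsf e(R+1)+h$. Then $\nu(E^\circ)\ge 2N^{-1/4}$ and $\mathcal N(E^\circ)\ge N^{-1/4}$. Uniformly over $E\le E^\circ$ with $\mathcal N(E)\ge N^{-2}$,*
$$
\nu(E+t)=(1+o(1))\,\mathcal N(E)\quad(|t|\le4\eta),\qquad F(E+3\eta)\le2N^\beta\mathcal N(E).
$$

*Proof.* Keep $N$ and all parameters fixed, and consider $H^+$ on $G_n$ with $n\to\infty$. Let $\mathcal X$ be the set of exceptional vertices of $G_n$, so that $\mathbb E|\mathcal X|\le nN^{-10}$. For large $n$, the graph $G'=G_n\setminus\mathcal X$ is tame and has defect $0$. Statement (B.1) applies to $G'$ at all but $N^\beta|\mathcal X|$ vertices.

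An island with exactly one eigenvalue at most $E+h$ is counted by its leader. An island with $k\ge2$ such eigenvalues has at least $k$ vertices, and each of them satisfies $\mu_2(B_x^+)\le E+h$. So interlacing and (A.5) give, for $E\le E^\circ$,
$$
\sum_xI_x(E)-N^\beta|\mathcal X|\ \le\ n_{G_n}(E)\ \le\ \sum_x\Big(I_x(E+h)+\mathbf 1\{\mu_2(B_x^+)\le E+h\}\Big)+2N^\beta|\mathcal X| .
$$
Take expectations, divide by $n$, and let $n\to\infty$. With Lemma B.1(a) we obtain
$$
\nu(E)-N^{-8}\le\mathcal N(E)\le\nu(E+h)+F(E+h)^2+N^{-8}.\tag{B.2}
$$

Lemmas A.5(a) and B.1(b) give $\nu(E^\circ)\ge2N^{-1/4}$, and hence $\mathcal N(E^\circ)\ge N^{-1/4}$. Lemmas A.5(b) and B.1(b) give
$$F(E+h)^2\le N^{2\beta-c_1}\nu(E+2h)+N^{-9}.$$
Since $E^\circ+4\eta\le E_*$, Lemma B.1(c) gives
$$\nu(E+4\eta)\le(1+o(1))\,\nu(E-4\eta)+2N^{-8}.$$
Inserting these two bounds in (B.2) proves the claim for $\nu$. The claim for $F$ then follows from Lemma B.1(b). $\square$

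### B.3 The good event on $G_N$

This subsection uses Theorem 3.1, whose proof in Section C.1 does not depend on it. Let $\mathcal T$ be the set of $x\in G_N$ for which $B_x^+$ is a tree, so that $|\mathcal T^c|\le N^\beta$. For $E\le E_*$, let $\mathcal G(E)$ be the following event.

1. $G_N$ is tame and has defect at most $\iota$. If $\iota=1$, then also $\lambda_0\le(E_0+\lambda_*(w))/2$.
2. $\mu_1(B_x^+)>E_*$ for all $x\notin\mathcal T$.
3. $\mu_2(B_x^+)>E$ for all $x\in\mathcal T$.

Tameness fails with probability at most $N^{-9}$. By Assumption 2.1(i), $H^+$ has defect $0$. Likewise $H^-$ always has defect at most $1$, with $Z=d\mathbf 1\mathbf 1^*/N$. If $w>w_c$, then Theorem 3.1 at disorder $\zeta w>w_c$ shows that $H^-$ has defect $0$ w.h.p. Lemmas A.5(b) and B.1(a) now give
$$
\mathbb P(\mathcal G(E)^c)\le o(1)+N^{2\beta-c_1}+NF(E)^2.\tag{B.3}
$$

On $\mathcal G(E)$, an island $\Lambda$ with $\mu_1(\Lambda)\le E$ lies in $\mathcal T$, is a tree, and has exactly one eigenvalue at most $E$. For $x\in\Lambda$, no other such island meets $B_x$, because otherwise $\mu_2(B_x^+)\le E$. In particular, for $E'\le E$,
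$$
n_\Omega(E')=Y(E'):=\sum_{x\in\mathcal T}I_x(E').\tag{B.4}
$$

Every island has $H_\Lambda\ge E_0$. So if $\iota=1$, the eigenvalue $\lambda_0$ must be matched in Proposition A.6 by an eigenvalue of $H'$. All other eigenvalues of $H'$ exceed $E_*+R^{-4}$, and if $\iota=0$ they all do. Hence, on $\mathcal G(E)$,
$$
|\lambda_k-\mu_k(\Omega)|\le h\qquad\text{whenever }\min\{\lambda_k,\mu_k(\Omega)\}\le E_*.\tag{B.5}
$$

Finally, $\mathbb EY(E)=|\mathcal T|\nu(E)$, and local dependence gives $\operatorname{Var}Y(E)\le N^\beta\,\mathbb EY(E)$. On the tame event, $n_{G_N}(E)\ge Y(E)$. By Chebyshev's inequality,
$$
N\nu(E)\ge\tfrac12N^{2\beta}\quad\Longrightarrow\quad n_{G_N}(E)\ge\tfrac12N\nu(E)\ \text{ w.h.p.}\tag{B.6}
$$

## Appendix C. Proof of the results of Section 3

### C.1 Proof of Theorem 3.1

Let $\varsigma_N$ be the spectral measure of $H^-$ at the vector $N^{-1/2}\mathbf 1$. Its $k$-th moment is $N^{-1}\sum_x((H^-)^k\mathbf 1)(x)$, an average of bounded, locally dependent variables. It converges in probability to $\mathbb E[((H^-_{\mathbb T})^k\mathbf 1)(o)]$. Hence $\varsigma_N$ converges weakly in probability to the compactly supported measure $\varsigma$ with these moments. Define
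$$
\lambda_*(w):=\min\{E_0,\ \min\operatorname{supp}\varsigma\}.\tag{C.1}
$$

Let $\lambda$ be the smallest eigenvalue of $H^-$, with normalized eigenvector $\psi$. The convergence of $\varsigma_N$ and of the eigenvalue distribution shows that $\lambda\le\lambda_*+t$ w.h.p., for each $t>0$. In the other direction, Assumption 2.1(i) gives
$$
\lambda\ge E_0-o(1)-d\,\langle\psi,\mathbf 1\rangle^2/N.\tag{C.2}
$$
So $\lambda\le\lambda_*-t$ forces $\varsigma_N((-\infty,\lambda_*-t])\ge t/(2d)$, which has probability $o(1)$. Thus $\lambda\to\lambda_*$. If $\lambda_*<E_0$, then (C.2) also gives $\|\psi\|_1\ge c\sqrt N$ w.h.p.

The function $\lambda_*$ is nondecreasing and $1$-Lipschitz in $w$, because $\lambda$ is. Put $w_c=\inf\{w:\lambda_*(w)=E_0\}$. The mean of $\varsigma$ is $-d+w\,\mathbb E\omega_x$, and $d-2\sqrt q=(\sqrt q-1)^2$. This gives the lower bound on $w_c$.

It remains to show that $w_c<\infty$. Call $x$ low if $\omega_x\le v'$. By Assumption 2.1(ii) and (A.1), we can choose $\ell\asymp\log N$ and $v'>0$, independently of $w$, so that $G_N$ is tame w.h.p. Write $A=A_{\rm hi}+A'$, where $A_{\rm hi}$ consists of the high edges.

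In each nontrivial component of the graph of $A'$, at least a fraction $1/(d+1)$ of the vertices are low. By (A.2), the component has fewer than $\ell$ vertices, and so at most one cycle. Hence $\|A'\|\le2\sqrt q$. Since $A_{\rm hi}\le d\mathbf 1_{\rm hi}$, we get $H^-\ge E_0$ whenever $wv'\ge d$. $\square$

### C.2 Proof of Theorem 3.3

(1) W.h.p. $G_N$ is tame with defect at most $\iota$. Then all clusters have fewer than $\ell$ vertices, and Lemma A.4 gives $\lambda_1\ge\mathsf e(\log_q\ell+C_1)$. By Proposition B.2 and (B.6), w.h.p. there are at least $N^{3/4}$ eigenvalues below $E^\circ\le\mathsf e(R)$. Both $\log_q\ell$ and $R$ equal $\log_q\log N+O(1)$, and
$$\mathsf e(R)=E_0+\frac{\pi^2\sqrt q}{(R+O(1/R))^{2}}.$$
This proves (1).

(2) For $t>0$, let $E_t$ be the largest energy with $N\mathcal N(E_t)=t$. Then $N\mathcal N(\lambda)\le t$ if and only if $\lambda\le E_t$. Fix $0<t_1<\dots<t_m$ and put $E=E_{t_m}$. By Proposition B.2 and (B.3), the event $\mathcal G(E+h)$ holds w.h.p. On this event, (B.4) and (B.5) give
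$$
Y(E_{t_i}-h)\le\#\{k\ge1:\lambda_k\le E_{t_i}\}\le Y(E_{t_i}+h).
$$
By Proposition B.2, both bounds have expectation $t_i+o(1)$. So the middle quantity equals $Y(E_{t_i})$ w.h.p.

Apply (T5) to the indicators $I_x(E_{t_i})-I_x(E_{t_{i-1}})$, for $x\in\mathcal T$ and $1\le i\le m$, with $I_x(E_{t_0}):=0$. Two indicators are declared neighbours when their vertices are within distance $2\ell$. Then $b_1\le N^{1+\beta}\nu(E)^2=o(1)$.

Distinct indicators at the same vertex have product zero. Suppose $x\ne y$ are within distance $2\ell$, that $I_x(E)=I_y(E)=1$, and that $G_N$ is tame. Then $x$ and $y$ lead two distinct islands inside $B_x^+$, so $\mu_2(B_x^+)\le E$. By Lemma B.1(a) and Proposition B.2,
$$
b_2\le N^{1+\beta}\big(F(E)^2+N^{-9}\big)\le CN^{3\beta-1}=o(1).
$$
The increments of $Y(E_{t_i})$ therefore converge jointly to independent Poisson variables with means $t_i-t_{i-1}$, where $t_0=0$. This proves (2). $\square$

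## Appendix D. Proof of Theorem 4.2

Take $\beta\le\varepsilon/7$. We may assume $M\le N^{1/2-4\beta}$, since otherwise the bound is trivial. Put $M'=MN^{2\beta}$ and choose $E$ with $N\mathcal N(E)=M'$. By Proposition B.2, $E\le E^\circ$ and
$$NF(E+3\eta)^2\le4N^{-2\beta}.$$
By (B.3) and (B.6), w.h.p. the event $\mathcal G(E+\eta)$ holds and $\lambda_M\le E$. Steps 1 and 2 take place on this event.

Let $\Lambda^1,\Lambda^2,\dots$ be the islands with ground energy at most $E+\eta$. Let $u_j$ be their normalized ground states, and let $y_j\in\Lambda^j$ be the vertices supplied by Lemma A.7.

**Step 1: expansion over the islands.** Let $\psi=\psi_k$ and $\lambda=\lambda_k$ with $1\le k\le M$. Then $\lambda\in[E_0-h,E]$. On the orthogonal complement of the $u_j$, the spectrum of $H_\Omega P\oplus H'$ is at distance at least $\eta$ from $\lambda$. Proposition A.6 therefore gives
$$
\psi=\sum_jc_ju_j+\xi,\qquad\xi\perp u_j,\qquad\|\xi\|\le h/\eta=\eta.\tag{D.1}
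$$
The $u_j$ have disjoint supports and $\eta^2=o(a)$. Hence
$$
\sum_j\psi(y_j)^2\ge a/2.\tag{D.2}
$$

**Step 2: non-resonant eigenvectors are localized.** For $x\in\mathcal T$, let $\widetilde H$ be obtained from $H$ by replacing the potential on $B_x$ with an independent copy. It has the same law as $H$. Let $(\widetilde\lambda_i,\widetilde\psi_i)$ be its eigenpairs with $\widetilde\lambda_i\le E+2\eta$, and let $\widetilde P$ be the corresponding spectral projection. Put $a_i=\|\widetilde\psi_i\mathbf 1_{B_x}\|$. Define the set of resonant energies by
$$
\mathcal R_x:=\{\widetilde\lambda_i\}_i\ \cup\ \Big\{z\in\mathbb R:\ \sum_i\frac{a_i^2}{(\widetilde\lambda_i-z)^2}>\eta^2\Big\}.
$$
The intervals $|z-\widetilde\lambda_i|\le a_i/\eta$ have total length at most $2\eta^{-1}\sum_ia_i$. Outside them, the sum has integral at most $2\eta\sum_ia_i$. By Markov's inequality,
$$
|\mathcal R_x|\le4\eta^{-1}\sum_ia_i.\tag{D.3}
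$$

Suppose that $\lambda\notin\mathcal R_x$ for some $x=y_j$. The vector $(\widetilde H-\lambda)\psi=(\widetilde H-H)\psi$ is supported in $B_x$ and has norm at most $w$. Hence
$$\|\widetilde P\psi\|\le w\eta.$$

Let $\mathcal U$ be the span of the $u_i$ with $i\ne j$. The corresponding islands do not meet $B_x$, so $\widetilde H=H$ on $\mathcal U$. By Proposition A.6(b) and (T4), $\|(1-\widetilde P)|_{\mathcal U}\|\le h/\eta=\eta$. For $f=\sum_{i\ne j}c_iu_i$, it follows that
$$
\|f\|^2=\langle f,\psi\rangle\le\|f\|\,\|\widetilde P\psi\|+\|(1-\widetilde P)f\|\le(w+1)\eta\,\|f\| .
$$
Together with (D.1), this gives $\|\psi-c_ju_j\|\le(w+2)\eta$.

By Lemma A.3 and Proposition A.6(a), for each integer $t\ge0$ there is a connected set $U$ with
$$
|U|\le(d+2)^{2t+2}\ell,\qquad\|\psi\mathbf 1_{U^c}\|\le CR^3e^{-\kappa t}+(w+2)N^{-\sigma}.
$$
Given $T$, take the largest $t$ for which the bound on $|U|$ is at most $T\log N$. If there is no such $t$, then $T$ is bounded and Definition 4.1 holds trivially. We conclude that $\psi$ is $c$-localized, with $c>0$ independent of $N$, $M$ and $k$.

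**Step 3: resonances are rare.** Let $\mathcal A_x$ be the event that $\mu_1(B_x)\le E+\eta$ after $V_x$ has been replaced by $v$. It holds at $x=y_j$, because $y_j$ is high and $\Lambda^j\subset B_{y_j}$. Put
$$
X:=\sum_{x\in\mathcal T}\mathbf 1_{\mathcal A_x}\,\big\langle\delta_x,\mathbf 1_{\mathcal R_x}(H)\,\delta_x\big\rangle .
$$
If $\psi_k$ with $k\le M$ is not $c$-localized, then by Step 2 its eigenvalue lies in $\mathcal R_{y_j}$ for every $j$. By (D.2), it contributes at least $a/2$ to $X$. So, w.h.p., there are at most $2X/a$ such eigenvectors.

We now bound $\mathbb EX$ without restricting to the good event. The variable $V_x$, the event $\mathcal A_x$ and the set $\mathcal R_x$ are independent. Indeed, $\mathcal A_x$ depends only on the potential in $B_x\setminus\{x\}$, and $\mathcal R_x$ does not depend on the original potential in $B_x$. Integrating first over $V_x$ with (T2), we get
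$$
\mathbb EX\le C\sum_{x\in\mathcal T}\mathbb P(\mathcal A_x)\,\mathbb E|\mathcal R_x| .
$$
The events $\mathcal A_x$ and $\{V_x\le v\}$ together imply $\mu_1(B_x)\le E+\eta$. So, by Proposition B.2,
$$\mathbb P(\mathcal A_x)\le p^{-1}F(E+\eta)\le CN^{\beta-1}M'.$$

For any unit vector $\phi$, the Cauchy–Schwarz inequality gives $\sum_x\|\phi\mathbf 1_{B_x}\|\le N^{(1+\beta)/2}$. As $\widetilde H$ has the law of $H$, (D.3) yields
$$
\sum_{x\in\mathcal T}\mathbb E|\mathcal R_x|\le4\eta^{-1}N^{(1+\beta)/2}\ \mathbb E\,n_{G_N}(E+2\eta).
$$
To bound the last expectation, use (A.5) with $j=1$ on the tame event, and count islands as in the proof of Proposition B.2. This gives
$$
\mathbb E\,n_{G_N}(E+2\eta)\le1+N\nu(E+3\eta)+NF(E+3\eta)^2+N^{2\beta-c_1}+N^{-8}\le CM'.
$$
Since $\eta^{-1}\le N^\beta$, we obtain
$$
\mathbb EX\le C\,M'^2N^{-1/2+5\beta/2}=C\,M^2N^{-1/2+13\beta/2}.
$$
Recall that $a=(\log N)^{-C}$. Markov's inequality now gives $2X/a\le M^2N^{-1/2+7\beta}$ w.h.p., which completes the proof. $\square$
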